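\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\title{H\"older continuity of measures for smooth maps\\ with a dominant volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a $C^\infty$ self-map of a closed manifold of any dimension, possibly non-invertible and with critical points. Suppose that volumes of discs grow strictly faster in one dimension $k\ge1$ than in any other. We show that pull-back by $f$ is quasi-compact on a Banach space of H\"older functionals on $k$-discs, and that the same space serves all nearby maps. We deduce that $f$ has finitely many ergodic measures of maximal entropy, each exponentially mixing up to a period. We also obtain an EKP inequality with exponent $1/2$, and H\"older bounds for the change of the entropy and of these measures when $f$ is perturbed. The results extend to equilibrium states.
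\end{abstract}

\section{Introduction}

When a dynamical system has a single measure of maximal entropy $\mu_0$, one may ask how close to $\mu_0$ an invariant measure $\nu$ of almost maximal entropy must be. An answer of the form
\begin{equation}\label{eq:ekp}
\left|\int\psi\,d\nu-\int\psi\,d\mu_0\right|\le C\|\psi\|\,\big(h(\mu_0)-h(\nu)\big)^{\rho}
\end{equation}
is called an EKP inequality, after Einsiedler, Kadyrov and Polo. Polo \cite{P} obtained $\rho=1/3$ for hyperbolic toral automorphisms, and Kadyrov \cite{K} obtained $\rho=1/2$ for subshifts of finite type. R\"uhr and Sarig \cite{RS} showed that $1/2$ is optimal, and that for countable Markov shifts the inequality characterises strong positive recurrence (SPR). Kim and Mor \cite{KM} proved it on homogeneous spaces. Iommi, Terhesiu and Todd \cite{ITT}, whose paper is our starting point, read \eqref{eq:ekp} as H\"older continuity of measures. They studied it for weakly hyperbolic systems modelled on Gibbs--Markov maps, through the regularity of the pressure function.

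A general smooth map comes with no such model, and even the finiteness of its ergodic measures of maximal entropy is a serious problem. Buzzi proved finiteness for $C^\infty$ interval maps of positive entropy \cite{Bu1} and for entropy-expanding maps \cite{Bu3}. Buzzi, Crovisier and Sarig proved it for $C^\infty$ surface diffeomorphisms of positive entropy \cite{BCS1}. They later obtained SPR, exponential mixing and \eqref{eq:ekp} in that setting \cite{BCS3}; see Luo and Yang \cite{LY} for equilibrium states. Ghezal \cite{Gh} proved finiteness for saddle surface endomorphisms without critical points. In higher dimension, Burguet, Liao and Tong \cite{BLT} obtained SPR and continuity of the entropy on an open class of diffeomorphisms. The finiteness and mixing results rest on a symbolic model built for each individual map.

In this article we treat $C^\infty$ maps in every dimension and with any positive number of unstable directions. We assume nothing about invertibility, the critical set or invariant cones, and we use no symbolic model.

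There is a single assumption. Let $v_j$ be the exponential growth rate of the volume of $j$-dimensional discs under $f$, counted with multiplicity. By the theorems of Newhouse \cite{N1} and Yomdin \cite{Y}, $h_{\rm top}(f)=\max_jv_j$. We assume that this maximum is positive and is \emph{attained only once}, say at $j=k$. This is the real counterpart of a dominant dynamical degree in complex dynamics. We prove the following.
\begin{itemize}
\item[(a)] There are finitely many ergodic measures of maximal entropy, and each is exponentially mixing up to a period (Theorem~\ref{thm:finite}).
\item[(b)] The assumption is open, and $|h_{\rm top}(g)-h_{\rm top}(g')|\le C\|g-g'\|_\infty^\beta$ on a $C^\infty$ neighbourhood of $f$ (Theorem~\ref{thm:holder}).
\item[(c)] For $g$ in this neighbourhood and any $g$-invariant probability measure $\nu$, there is a measure of maximal entropy $\mu$ of $f$ such that
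\[
\left|\int\psi\,d\nu-\int\psi\,d\mu\right|\le C\|\psi\|_{C^{k+1}}\sqrt{h_{\rm top}(g)-h_g(\nu)+\|f-g\|_\infty^\beta}
\]
for all $\psi$ (Theorem~\ref{thm:ekp}). For $g=f$ this is an EKP inequality with the optimal exponent.
\end{itemize}
If the maximum is attained twice, then finiteness and even continuity of the entropy can fail (Remark~\ref{rmk:sharp}).

The proofs are based on Proposition~\ref{prop:spec}. We let $f$ act by pull-back on unoriented $k$-dimensional volume elements. We regard these as functions on a compact space of $k$-discs and give them a H\"older norm. Domination forces two nearby discs to approach each other under iteration, except on an exponentially small proportion of their pieces. This yields a Lasota--Yorke inequality. The pressure is then the logarithm of an isolated eigenvalue, and we pass from the pressure to (c) as in \cite{RS,ITT}.

Several ideas come from earlier work. Norms defined by testing on discs, and by comparing nearby discs, were used for hyperbolic maps by Gou\"ezel and Liverani \cite{GL} and by Demers and Liverani \cite{DL}. H\"older functionals on currents appear in the work of Dinh and Sibony \cite{DS}. Our subdivisions are those of Yomdin and Gromov \cite{Y,Gr}. The principle that degenerate unstable discs lose entropy comes from \cite{Bu2,BCS2,Bur}.

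Section~\ref{sec:app} gives examples, including maps with folds in every dimension and suspension semiflows.

\section{Smooth maps with a dominant volume growth}

\subsection{Thermodynamic formalism for smooth maps}

Let $M\subset\R^D$ be a closed $C^\infty$ manifold of dimension $d$, and let $f:M\to M$ be $C^\infty$. Distances are measured in $\R^D$. We extend maps to a neighbourhood of $M$ by composing with the nearest point projection. Neighbourhoods of $f$ are taken in $C^\infty(M,M)$.

Let $\phi:M\to\R$ be continuous, with Birkhoff sums $S_n\phi$. For an invariant probability measure $\nu$ we write $\nu(\phi)=\int\phi\,d\nu$ and
\[
P_\nu(f,\phi)=h_f(\nu)+\nu(\phi),\qquad P(f,\phi)=\sup_\nu P_\nu(f,\phi).
\]
Maximisers are called equilibrium states. The entropy of a $C^\infty$ map is upper semicontinuous in the measure \cite{N2,Bu1}. Hence equilibrium states exist. Moreover, the right and left derivatives of $s\mapsto P(f,\phi+s\psi)$ at $0$ are the largest and smallest integrals of $\psi$ against them.

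Let $B_n(x,\delta)=\{y:|f^iy-f^ix|\le\delta\text{ for }0\le i\le n\}$. For $Y\subset M$ put
\[
Z_n(Y,\delta)=\inf\Big\{\sum_{x\in E}e^{S_n\phi(x)}:\ E\subset M\text{ finite},\ Y\subset\bigcup_{x\in E}B_n(x,\delta)\Big\}.
\]
The variational principle reads $P(f,\phi)=\sup_\delta\limsup_n\frac1n\log Z_n(M,\delta)$.

Lyapunov exponents are denoted by $\chi_1\ge\dots\ge\chi_d\ge-\infty$, and $\chi_{d+1}=-\infty$. We only use the one-sided Oseledets theorem \cite{R}, which needs no invertibility. The singular values of a linear map are $s_1\ge s_2\ge\cdots$, completed by zeros.

\subsection{Volume growth and the main assumption}

Write $I^j=[0,1]^j$. Given $r$, a $C^r$ map $\sigma$ on $I^j$ is called \emph{bounded} if $\|D^i\sigma\|\le1$ for $1\le i\le r$. Let $\cC^r_j$ be the set of bounded maps $I^j\to M$, which we call \emph{cubes}. They need not be immersions. We write compositions by juxtaposition. For $0\le j\le d$ define
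\begin{align*}
v_j(f,\phi)&=\inf_r\ \limsup_n\frac1n\log\sup_{\sigma\in\cC^r_j}\int_{I^j}e^{S_n\phi(\sigma(t))}\,\|\Lambda^jD(f^n\sigma)(t)\|\,dt,\\
Q_j(f,\phi)&=\inf_r\ \sup_{\delta>0}\ \limsup_n\frac1n\log\sup_{\sigma\in\cC^r_j}Z_n(\sigma(I^j),\delta).
\end{align*}
For $\phi=0$ the $Q_j$ are Buzzi's dimensional entropies \cite{Bu2}. We have
\[
v_0=\max_\nu\nu(\phi)=Q_0\le Q_1\le\dots\le Q_d=P,
\]
where, as below, the arguments $(f,\phi)$ are omitted. Our assumption concerns an integer $1\le k\le d$.
\begin{itemize}
\item[(VG)] $v_k(f,\phi)>v_j(f,\phi)$ for every $j\ne k$.
\end{itemize}
We will show that it is equivalent to the following two conditions together.
\begin{itemize}
\item[(VG0)] $Q_{k-1}<P$.
\item[(VG1)] There is $c>0$ such that every ergodic $\nu$ with $P_\nu>P-c$ has $\chi_{k+1}(\nu)<-c$.
\end{itemize}

\subsection{Key propositions}

Item (i) of the first proposition is a weighted form of the Newhouse--Yomdin theorem.

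\begin{prop}\label{prop:vg}
Let $\phi$ be continuous.
\begin{itemize}
\item[(i)] $Q_j=\max_{i\le j}v_i$. In particular $P=\max_iv_i$.
\item[(ii)] (VG) holds if and only if (VG0) and (VG1) hold.
\end{itemize}
\end{prop}

A \emph{density} is a complex function $u(x,V)$, where $x\in M$ and $V$ is a simple $k$-vector of $T_xM$, which is Lipschitz on $\{|V|\le1\}$ and satisfies $u(x,tV)=|t|u(x,V)$ for real $t$. The basic example is ${\rm Vol}(x,V)=|V|$. Set
\begin{align*}
u(\sigma)&=\int_{I^k}u(\sigma,\partial_1\sigma\wedge\dots\wedge\partial_k\sigma)\,dt,\\
(\cL_{g,\varphi}u)(x,V)&=e^{\varphi(x)}u(gx,\Lambda^kDg_xV).
\end{align*}
Let $\mathcal K$ be the closure of $\cC^r_k$ in the uniform norm. It is compact, and on it uniform convergence implies $C^1$ convergence. For $0<\alpha\le1/2$ and a function $\ell$ on $\mathcal K$, put
\[
|\ell|_w=\sup_{\mathcal K}|\ell|,\qquad[\ell]=\sup_{\sigma\ne\tilde\sigma}\frac{|\ell(\sigma)-\ell(\tilde\sigma)|}{\|\sigma-\tilde\sigma\|_\infty^\alpha},\qquad\|\ell\|=|\ell|_w+[\ell].
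\]
We always take $r\ge2d+1$. The interpolation inequality
\begin{equation}\label{eq:interp}
\|\xi\|_{C^i}\le C\|\xi\|_\infty^{1-i/r}\|\xi\|_{C^r}^{i/r}
\end{equation}
shows that densities have finite norm. Let $\cB$ be their closure for $\|\cdot\|$. This space depends only on $M,k,r$ and $\alpha$. By the Arzel\`a--Ascoli theorem, its unit ball is totally bounded for $|\cdot|_w$.

\begin{prop}\label{prop:spec}
Assume (VG), with $\phi\in C^{k+1}(M,\R)$. There exist $r$, $\alpha$, constants $C$ and $0<\vartheta<e^{P(f,\phi)}<b$, and open neighbourhoods $\cU$ of $f$ and $\cV$ of $\phi$ in $C^{k+1}(M,\mathbb C)$, such that the following hold for $g,g'\in\cU$, $\varphi,\varphi'\in\cV$ and $\cL=\cL_{g,\varphi}$.
\begin{itemize}
\item[(i)] Multiplication by $\psi\in C^{k+1}$ has norm at most $C\|\psi\|_{C^{k+1}}$ on $\cB$, and
\[
|(\cL_{g,\varphi}-\cL_{g',\varphi'})\ell|_w\le C\big(\|g-g'\|_\infty^\alpha+\|\varphi-\varphi'\|_{C^{k+1}}\big)\|\ell\|.
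\]
\item[(ii)] $|\cL^n\ell|_w\le b^n|\ell|_w$ and $\|\cL^n\ell\|\le C\vartheta^n\|\ell\|+Cb^n|\ell|_w$ for all $n$. The essential spectral radius of $\cL$ is at most $\vartheta$.
\item[(iii)] Every eigenvalue of $\cL$ has modulus at most $e^{P(g,\re\varphi)}$. If $\varphi$ is real, then $(g,\varphi)$ satisfies (VG), and $e^{P(g,\varphi)}$ is an eigenvalue larger than $\vartheta$.
\end{itemize}
\end{prop}

\subsection{Main Theorems}

In the three theorems, $f$ is a $C^\infty$ self-map of $M$, $\phi\in C^{k+1}(M,\R)$, and (VG) holds. Statements (a)--(c) of the introduction are the case $\phi=0$.

\begin{thm}\label{thm:finite}
The pair $(f,\phi)$ has finitely many ergodic equilibrium states. For each of them, $\mu$, there are $q\ge1$, $C>0$ and $\vartheta_1<1$ such that
\[
\big|\mu(\psi_1\cdot\psi_2\circ f^{qn})-\mu\big(\psi_1\,\mathbb E_\mu(\psi_2\,|\,\mathcal I_q)\big)\big|\le C\vartheta_1^n\|\psi_1\|_{C^{k+1}}\|\psi_2\|_{C^{k+1}}
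\]
for all $n\ge0$ and $\psi_1,\psi_2\in C^{k+1}$. Here $\mathcal I_q$ is the $\sigma$-algebra of $f^q$-invariant sets.
\end{thm}

\begin{thm}\label{thm:holder}
There are $C,\beta>0$ and neighbourhoods $\cU$ of $f$ and $\cV$ of $\phi$ in $C^{k+1}$ such that, for all $g,g'\in\cU$ and real $\varphi\in\cV$,
\[
|P(g,\varphi)-P(g',\varphi)|\le C\|g-g'\|_\infty^\beta.
\]
\end{thm}

\begin{thm}\label{thm:ekp}
With $\cU$ and $\beta$ as above, there is $C>0$ with the following property. For every $g\in\cU$ and every $g$-invariant probability measure $\nu$, there is an equilibrium state $\mu$ of $(f,\phi)$ such that, for all $\psi\in C^{k+1}$,
\[
|\nu(\psi)-\mu(\psi)|\le C\|\psi\|_{C^{k+1}}\sqrt{P(g,\phi)-P_\nu(g,\phi)+\|f-g\|_\infty^\beta}.
\]
\end{thm}

\begin{rmk}\label{rmk:sharp}
The inequality in (VG) has to be strict. The map $(x,t)\mapsto(2x,t)$ of $\T^2$ has $v_1=v_2$, and it has uncountably many ergodic measures of maximal entropy.

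Next, consider $(x,t)\mapsto(a_t(x),t)$, where $a_0$ has positive entropy and $a_t$ is constant for $t$ outside a small interval. Replace the second coordinate by a nearby Morse--Smale diffeomorphism whose fixed points avoid that interval. The entropy drops to zero.
\end{rmk}

\begin{rmk}
We do not obtain an explicit $\beta$. Also, our observables are $C^{k+1}$, whereas \cite{BCS3} allows H\"older observables for SPR diffeomorphisms. By mollification, Theorems~\ref{thm:finite} and~\ref{thm:ekp} hold for H\"older observables with smaller exponents.
\end{rmk}

\section{Subdivisions and volume growth}

In this section we prove Proposition~\ref{prop:vg}(i) and one half of (ii). Fix $\lambda>0$ such that $e^\lambda$ exceeds the Lipschitz constant of $f$. We write $C_r$ for constants depending only on $r$ and $M$.

\subsection{Semialgebraic estimates}

We use two facts about a compact semialgebraic subset $S$ of a unit cube. The bounds in them depend only on $r$, the ambient dimension, and the number and degrees of the polynomials describing $S$.
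\begin{itemize}
\item \emph{The algebraic lemma} \cite[\S3.3]{Gr}, \cite{KPV}. If $\dim S\le j$, then $S$ is the union of the images of boundedly many bounded $C^r$ maps on $I^j$. If $S$ has pure dimension $j$, their restrictions to the open cube can be taken injective, with pairwise disjoint images.
\item Two points in one component of $S$ are joined in $S$ by a piecewise $C^1$ path of bounded length \cite[Chapter 4]{YC}.
\end{itemize}

A \emph{subdivision} is a finite family $\Theta$ of $C^r$ maps $\theta:I^j\to I^j$, called \emph{pieces}, with three properties. Their images cover $I^j$. Their restrictions to the open cube are injective, with disjoint images. Finally, $\gamma\theta$ is bounded for every bounded map $\gamma$ into a Euclidean space.

The last property implies that $\theta$ is bounded. For a map with derivatives at most $C_r$, it can be arranged by cutting $I^j$ into boundedly many equal subcubes. Subdividing the pieces of a subdivision gives a subdivision. If $j=k$, then $u(\sigma)=\sum_\theta u(\sigma\theta)$ for every density $u$.

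The first lemma is Yomdin's argument, arranged so that the pieces do not overlap.

\begin{lemma}\label{lem:yomdin}
Let $\eta>0$ and let $r$ be large. There is $\delta>0$ such that, for all large $n$, every $\sigma\in\cC^r_j$, $j\le d$, has a subdivision with the following properties. The cubes $f^i\sigma\theta$, $0\le i\le n$, are bounded. The sum $S_n\phi$ varies by at most $\eta n$ on each $\sigma\theta$. The weights $W(\theta)=\sup e^{S_n\phi\circ\sigma\theta}$ satisfy
\begin{equation}\label{eq:mult}
\sum_{\theta:\ \sigma\theta(I^j)\cap Y\ne\emptyset}W(\theta)\le e^{\eta n}Z_n(Y,\delta)\qquad\text{for all }Y\subset M.
\end{equation}
\end{lemma}

\begin{proof}
Let $F=f^p$. Call $\gamma$ $\delta$-bounded if $\gamma/\delta$ is bounded. If $\delta$ is small in terms of $p$ and $r$, then for such $\gamma$ the cubes $f^i\gamma$, $i\le p$, are bounded, and $\|D^r(F\gamma)\|\le2e^{\lambda p}\delta$.

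Cut $I^j$ into $\lceil(2e^{\lambda p})^{1/r}\rceil^j$ equal subcubes. After rescaling any one of them to $I^j$, the map $F\gamma/\delta$ differs from a polynomial $H$ of degree $r-1$ by at most $C_r$ in $C^r$ norm. For each half-open unit lattice cube $J\subset\R^D$, apply the algebraic lemma to the graph of $H$ over the closure of the interior of $H^{-1}J$. Then cut each resulting chart into $C_r$ equal subcubes. This gives a subdivision for which all $F\gamma\theta$ are $\delta$-bounded. A ball of radius $\delta$ meets at most $C_re^{\lambda pd/r}$ of their images.

Now cut $\sigma$ into $\lceil1/\delta\rceil^j$ cubes which are $\delta$-bounded, and iterate this step $\lfloor n/p\rfloor$ times. A ball $B_n(x,\delta)$ meets at most $\lceil1/\delta\rceil^d(C_re^{\lambda pd/r})^{n/p}$ of the sets $\sigma\theta(I^j)$. Choose $r$ and then $p$ so that this is at most $e^{\eta n/2}$ for large $n$. Take $\delta$ so small that $|S_n\phi-S_n\phi(x)|\le\eta n/2$ on each such set meeting $B_n(x,\delta)$. Summing over a cover of $Y$ gives \eqref{eq:mult}.
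\end{proof}

The second lemma is a variant of Yomdin's quantitative Sard theorem, cf.\ \cite{YC}.

\begin{lemma}\label{lem:thin}
Let $1\le k\le j\le d$, $\gamma\in\cC^r_j$ and $0<\kappa<1$. The set $\gamma(\{s_k(D\gamma)\le\kappa\})$ lies within distance $C_r\kappa$ of the union of the images of at most $C_r\kappa^{-j/(r-1)}$ elements of $\cC^r_{k-1}$.
\end{lemma}

\begin{proof}
Cut $I^j$ into at most $C_r\kappa^{-j/(r-1)}$ subcubes, on each of which $\gamma$ is $\kappa$-close in $C^1$ to a polynomial $H_0$ of degree $r-1$. Work on one subcube. The map $H(t)=(H_0(t),\kappa t)$ is an immersion, and
\[
\{s_k(D\gamma)\le\kappa\}\subset S:=\{s_k(DH)\le3\kappa\}.
\]
For a set $J$ of $k-1$ coordinates, let $H_J$ consist of these coordinates of $H$, and let $\omega_J$ be the wedge product of their differentials. Let $S_J$ be the subset of $S$ where $J$ maximises $|\omega_J|$. At a point of $S_J$, for a unit vector $e\in\ker DH_J$ and any coordinate $H_i$,
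\[
|dH_i(e)|\le\frac{|dH_i\wedge\omega_J|}{|\omega_J|}\le C_r\frac{\|\Lambda^kDH\|}{\|\Lambda^{k-1}DH\|}\le C_r\kappa.
\]
By the bound on lengths of paths, $H$ varies by at most $C_r\kappa$ on each component of each fibre of $H_J|_{S_J}$. So does $\gamma$.

Let $S_J'$ be the set of points that are local minima of their fibre for the lexicographic order. It is semialgebraic of bounded complexity, and it meets every component of every fibre. It meets each fibre in a finite set, since otherwise it would contain an arc in that fibre along which the order is strictly monotone. Hence $\dim S'_J\le k-1$. Parametrise its closure by the algebraic lemma, compose with $\gamma$, and cut into $C_r$ subcubes.
\end{proof}

\subsection{Iterated subdivisions}\label{sec:tree}

Fix $k\ge1$ and $\eta>0$. Take $r$ large, $\delta$ as in Lemma~\ref{lem:yomdin}, and $n$ large. Put $\kappa=\delta e^{-\lambda n}/(2C_r)$, with $C_r$ from Lemma~\ref{lem:thin}. A piece $\theta$ of the subdivision of $\gamma\in\cC^r_j$ is \emph{thin} if its image meets $\{s_k(D\gamma)\le\kappa\}$. Then
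\begin{equation}\label{eq:step}
\sum_\theta W(\theta)\le e^{(P+2\eta)n},\qquad\sum_{\theta\text{ thin}}W(\theta)\le e^{(Q_{k-1}+2\eta)n}.
\end{equation}
The first bound is \eqref{eq:mult} with $Y=M$. The second follows from \eqref{eq:mult} and Lemma~\ref{lem:thin}, because the $C_r\kappa$-neighbourhood of $B_n(x,\delta/2)$ lies in $B_n(x,\delta)$. If $j<k$, all pieces are thin, and the second bound holds because $Q_j\le Q_{k-1}$.

Starting from $\gamma_0=\sigma$, subdivide repeatedly: if $\theta_{i+1}$ is a piece for $\gamma_i$, put $\gamma_{i+1}=f^n\gamma_i\theta_{i+1}$. The maps $\theta=\theta_1\cdots\theta_q$ form a subdivision $\Theta_q$. We give them the weights $W(\theta)=\prod_iW(\theta_i)$. With $N=nq$, all $f^i\sigma\theta$, $i\le N$, are bounded, and
\[
e^{-\eta N}W(\theta)\le e^{S_N\phi\circ\sigma\theta}\le W(\theta).
\]
Applying \eqref{eq:mult} to the successive balls $B_n(f^{ni}x,\delta)$ gives
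\begin{equation}\label{eq:multN}
\sum_{\theta\in\Theta_q:\ \sigma\theta(I^j)\cap Y\ne\emptyset}W(\theta)\le e^{\eta N}Z_N(Y,\delta).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:vg}(i)]
A bounded cube has volume at most $1$, so Lemma~\ref{lem:yomdin} gives $v_j\le Q_j$. It remains to show $Q_j\le v:=\max(Q_{j-1},v_j)$ for $j\ge1$.

Use the construction above with $k=j$, and let $a_q$ be the total weight of $\Theta_q$. For each cube $\gamma_q$ there are two cases. Either all its pieces are thin, or $s_j(D\gamma_q)>\kappa$ somewhere. In the second case its volume is bounded below in terms of $\kappa$, since $\|D^2\gamma_q\|\le1$. Hence, for $r$ large and with $C$ independent of $q$ and $\sigma$,
\begin{align*}
a_{q+1}&\le e^{(v+2\eta)n}a_q+Ce^{\eta nq}\int e^{S_{nq}\phi\circ\sigma}\|\Lambda^jD(f^{nq}\sigma)\|\,dt\\
&\le e^{(v+2\eta)n}a_q+Ce^{(v+2\eta)nq}.
\end{align*}
So $a_q\le C(q+1)e^{(v+2\eta)nq}$. For any $\delta'>0$, cutting the pieces into small equal subcubes gives $Z_{nq}(\sigma(I^j),\delta')\le C(\delta')a_q$. Thus $Q_j\le v+2\eta$.
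\end{proof}

\subsection{Volume growth and exponents}

The next lemma follows the arguments of Przytycki \cite{Pr} and Newhouse \cite{N1}.

\begin{lemma}\label{lem:prz}
Let $\nu$ be ergodic with exactly $u$ positive exponents. If $j\ge\max(u,1)$ and $\chi_j>-\infty$, then $v_j\ge P_\nu+\sum_{u<i\le j}\chi_i$.
\end{lemma}

\begin{proof}
Fix $\eps>0$ and put $Y_x=B_n(x,e^{-4\eps n})$. The estimates below hold for $x$ in a set whose $\nu$-measure tends to $1$ as $n\to\infty$.

We first show that for $l\in\{u,j\}$, uniformly in $y\in Y_x$,
\begin{equation}\label{eq:wedge}
\|\Lambda^lDf^n_y\|=e^{n(\chi_1+\dots+\chi_l)+o(n)}.
\end{equation}
Cut the time interval into $q$ almost equal blocks, with $q$ large but fixed. By Kingman's theorem, \eqref{eq:wedge} holds at $y=x$, and its analogue holds for each block. So the product of the norms of the $q$ block matrices exceeds the norm of their product by a factor $e^{o(n)}$. Replacing $x$ by $y$ changes each block matrix by a relative error at most $e^{Cn/q-4\eps n}\le e^{-\eps n}$. Expanding the product proves \eqref{eq:wedge}.

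Next we bound the volume of $Y_x$ from below. In exponential charts along the orbit of $x$, the map reads $\xi\mapsto D_i\xi+R_i(\xi)$, with $R_i(0)=0$ and $\|DR_i(\xi)\|\le C|\xi|$. Let $E_i$ be the space of vectors at $f^ix$ with non-positive exponent. With respect to $E_i\oplus E_i^\perp$, the matrix $D_i$ is triangular. Its first diagonal block has non-positive exponents. Its second is invertible, with exponents $\chi_1,\dots,\chi_u>0$ and hence with log-integrable determinant. By Kingman's theorem, all products of consecutive first blocks, and the inverses of all products of consecutive second blocks, have norm at most $e^{\eps n}$ within the time interval $[0,n]$.

Prescribe the $E_0$-component $a$ of $\xi_0$ and the $E_n^\perp$-component $a'$ of $\xi_n$. Solve $\xi_{i+1}=D_i\xi_i+e_i$ backwards in the second component, and then forwards in the first. The solution has size at most $e^{3\eps n}\max(|a|,|a'|,\max_i|e_i|)$. If $|a|,|a'|\le e^{-7\eps n}$, the contraction principle therefore gives a true orbit with these data and with $|\xi_i|\le e^{-4\eps n}$. The map $y\mapsto(a,a')$ has Jacobian at most $C\|\Lambda^uDf_y^n\|$. Hence
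\[
\operatorname{vol}(Y_x)\ge e^{-n(\chi_1+\dots+\chi_u+7d\eps)+o(n)}.
\]
By Katok's entropy formula \cite{Ka}, we can find $e^{n(h_f(\nu)-\eps)}$ disjoint such sets. On them $S_n\phi=n\nu(\phi)+o(n)$. Together with \eqref{eq:wedge} this gives
\[
\int_Me^{S_n\phi}\|\Lambda^jDf^n\|\,d\operatorname{vol}\ge\exp n\Big(P_\nu+\sum_{u<i\le j}\chi_i-(7d+2)\eps\Big).
\]
By Fubini's theorem in finitely many charts, the left side is at most a constant times the supremum in the definition of $v_j$, for any $r$.
\end{proof}

Assume (VG), and let $\Delta=v_k-\max_{j\ne k}v_j$. Proposition~\ref{prop:vg}(i) gives $v_k=P$ and (VG0). Put $c=\Delta/(d+1)$. If $\chi_{k+1}(\nu)\ge-c$, then Lemma~\ref{lem:prz} with $j=\max(u,k+1)$ gives $P_\nu\le P-\Delta+dc=P-c$. So (VG1) holds.

\section{Refined estimates under (VG0) and (VG1)}

The following lemma is the main step. It says that on all but exponentially few pieces, a cube is flattened onto $k$ dimensions.

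\begin{lemma}\label{lem:core}
Assume (VG0) and (VG1). There is $c_1>0$ such that, for every $\eta_1>0$ and all large $r$, there are arbitrarily large $N$ with the following property. For some neighbourhood $\cU$ of $f$ and some constant $C_N$, every $\sigma\in\cC^r_j$, $j\le d$, has a subdivision into \emph{good} and \emph{bad} pieces, with weights $W(\theta)\ge\sup e^{S_N\phi\circ\sigma\theta}$, such that for all $g\in\cU$:
\begin{itemize}
\item[(i)] The cubes $g^i\sigma\theta$, $0\le i\le N$, are bounded.
\item[(ii)] The total weight is at most $e^{(P+\eta_1)N}$. The bad pieces have total weight at most $e^{(P-c_1)N}$. If $j<k$, all pieces are bad.
\item[(iii)] If $\theta$ is good, then $s_{k+1}(D(g^N\sigma\theta)(t))\le e^{-c_1N}s_{k+1}(D\sigma(\theta t))$ for all $t$.
\item[(iv)] Let $j=k$ and let $t$ lie in the image of a good piece. Then $t$ is at distance at least $1/C_N$ from $\partial I^k$. Moreover, there is a linear map $w:\R^D\to\R^k$ with $\|w\|\le C_N$ and
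\[
\|Dg^N_{\sigma(t)}({\rm Id}-D\sigma(t)w)\|\le e^{-c_1N}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Decrease $c$ in (VG1) so that $c\le P-Q_{k-1}$. Put
\[
\eps=\frac{c}{10(c+\lambda)},\qquad c_1=\frac{\eps c}2,\qquad\eta=\frac{\min(\eta_1,c_1)}4.
\]
Fix $r,\delta,n,\kappa$ as in Section~\ref{sec:tree}. Write $F=f^n$ and $N=nq$, where $q$ will be large.

\medskip\noindent\textbf{Regular orbits.}
For $1\le l\le L$, put $K_l=(8e^{\lambda nl}/\kappa)^k$. Let $G_{l,L}$ be the open set of $x$ for which some subspace $E\subset T_xM$ of codimension $k$ satisfies
\begin{equation}\label{eq:G}
\|DF^l|_E\|<\kappa/16,\qquad K_l\|DF^L|_E\|<\tfrac12e^{-cnL}.
\end{equation}
An Oseledets regular point with $\chi_{k+1}<-c$ lies in $G_{l,L}$ when $l$, and then $L$, is large enough. Let $X_q$ be the set of $x$ such that
\[
\#\{0\le i<q:F^ix\in G_{l,L}\}\le(1-\eps)q\qquad\text{for all }l\le L\le\sqrt q.
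\]
We claim that
\begin{equation}\label{eq:irreg}
\limsup_q\frac1{nq}\log Z_{nq}(X_q,\delta)\le P-\eps c.
\end{equation}
Apply Misiurewicz's proof of the variational principle \cite[Theorem 9.10]{W} to $F$, $S_n\phi$ and maximal separated subsets of the $X_q$. It produces an $F$-invariant measure $\nu$ such that $\frac1n(h_F(\nu)+\nu(S_n\phi))$ is at least the left side of \eqref{eq:irreg}. This measure is a limit of averages of empirical measures of points of $X_q$. As $G_{l,L}$ is open, $\nu(G_{l,L})\le1-\eps$ for all $l\le L$. By Fatou's lemma, $\nu\{\chi_{k+1}<-c\}\le1-\eps$.

The same bound holds for the $f$-invariant measure $\bar\nu=\frac1n\sum_{i<n}f^i_*\nu$, and $P_{\bar\nu}=\frac1n(h_F(\nu)+\nu(S_n\phi))$. Ergodic decomposition and (VG1) give $P_{\bar\nu}\le P-\eps c$. This proves the claim.

\medskip\noindent\textbf{Proof of items (i) and (ii).}
Call $\theta=\theta_1\cdots\theta_q\in\Theta_q$ bad in each of the following cases:
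\begin{itemize}
\item at least $\eps q$ of the $\theta_i$ are thin;
\item the image of $\sigma\theta$ meets $X_q$;
\item $j=k$ and the image of $\theta$ comes within $\delta e^{-\lambda N}/2$ of $\partial I^k$.
\end{itemize}
By \eqref{eq:step}, the first class has weight at most $2^qe^{(P-\eps c+2\eta)N}$. For the second we use \eqref{eq:multN} and \eqref{eq:irreg}. For the third we use \eqref{eq:multN} and the fact that the faces of $\sigma$ lie in $\cC^r_{k-1}$. For large $n$ and $q$, each class has weight at most $e^{(P-\eps c+3\eta)N}$.

Finally, cut each piece into $2^j$ equal subcubes, which inherit its weight and its label. This gives (ii). The derivatives of $f^i\sigma\theta$ are now at most $1/2$, so (i) holds when $\cU$ is small. This last cut preserves (iii) and (iv), so we ignore it from now on.

\medskip\noindent\textbf{Proof of item (iii).}
Let $\theta$ be good and $t\in I^j$. Put $t_i=\theta_{i+1}\cdots\theta_q(t)$, $x=\sigma(t_0)$, and
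\[
A_i=D(g^{ni}\sigma\theta_1\cdots\theta_i)(t_i).
\]
Call $i<q$ \emph{thick} if $\theta_{i+1}$ is not thin. For $\cU$ small we have
\begin{equation}\label{eq:A}
\begin{gathered}
A_{i+1}=Dg^n_{g^{ni}x}A_iB_i,\qquad\|B_i\|\le1,\qquad\|A_i\|\le2,\\
s_k(A_i)\ge\kappa/2\quad\text{for thick }i.
\end{gathered}
\end{equation}
The argument uses nothing else about the $A_i$. We always have $s_{k+1}(A_{i+1})\le e^{\lambda n}s_{k+1}(A_i)$.

Since $x\notin X_q$, there are $l\le L\le\sqrt q$ such that $F^ix\in G_{l,L}$ for more than $(1-\eps)q$ indices $i<q$. Suppose that $i$ is such an index, that $i+l$ is thick, and that $i+L\le q$. We claim that
\begin{equation}\label{eq:jump}
s_{k+1}(A_{i+L})\le e^{-cnL}s_{k+1}(A_i).
\end{equation}
By \eqref{eq:G} and uniform continuity, for $\cU$ small there is a subspace $E\subset T_{g^{ni}x}M$ of codimension $k$ with
\[
\|Dg^{nl}|_E\|\le\kappa/8,\qquad K_l\|Dg^{nL}|_E\|\le e^{-cnL}.
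\]
Let $\pi$ be the orthogonal projection of the tangent space onto $E^\perp$. We have $s_k(Dg^{nl}A_i)\ge s_k(A_{i+l})\ge\kappa/2$ and $\|Dg^{nl}({\rm Id}-\pi)A_i\|\le\kappa/4$. Therefore
\[
s_k(\pi A_i)\ge\kappa e^{-\lambda nl}/4.
\]
In particular $\ker(\pi A_i)$ has codimension $k$. Let $e$ be a unit vector in this kernel, so that $A_ie\in E$. Wedging $e$ with an orthonormal basis of the orthogonal complement of the kernel gives
\[
(\kappa e^{-\lambda nl}/4)^k\,|A_ie|\le\|\Lambda^{k+1}A_i\|\le2^ks_{k+1}(A_i).
\]
Thus $|A_ie|\le K_ls_{k+1}(A_i)$, and so $|Dg^{nL}A_ie|\le e^{-cnL}s_{k+1}(A_i)$. The min-max formula for singular values now gives \eqref{eq:jump}.

Let $q'$ be the last thick index. Then $q-q'\le2\eps q$. Move from $0$ to $q'$, jumping by $L$ whenever \eqref{eq:jump} applies and the jump does not pass $q'$, and by $1$ otherwise. There are at most $2\eps q+L\le3\eps q$ single steps. By the choice of $\eps$,
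\begin{equation}\label{eq:contr}
e^{\lambda n(q-q')}s_{k+1}(A_{q'})\le e^{5\eps\lambda N-(1-5\eps)cN}s_{k+1}(A_0)=e^{-cN/2}s_{k+1}(A_0).
\end{equation}
This proves (iii).

\medskip\noindent\textbf{Proof of item (iv).}
The claim about the boundary holds by the definition of bad pieces. We construct $w$ at the point $t_0$. For small $z>0$, the maps
\[
\tilde A_i(e,\xi)=A_ie+z\,Dg_x^{ni}\xi,\qquad(e,\xi)\in\R^k\times T_xM,
\]
also satisfy \eqref{eq:A}, with $B_i\oplus{\rm Id}$ in place of $B_i$. Hence they satisfy \eqref{eq:contr}. We have $s_{k+1}(\tilde A_0)\le z$. For a unit vector $\xi$,
\[
z\,\|\Lambda^kA_{q'}\|\operatorname{dist}\big(Dg^{nq'}\xi,\operatorname{Im}A_{q'}\big)\le\|\Lambda^{k+1}\tilde A_{q'}\|=\|\Lambda^k\tilde A_{q'}\|\,s_{k+1}(\tilde A_{q'}).
\]
Letting $z\to0$ shows that this distance is at most $e^{-cN/2-\lambda n(q-q')}$.

Write $A_{q'}=Dg^{nq'}D\sigma(t_0)B$ with $\|B\|\le1$, and let $A_{q'}^+$ be its pseudoinverse. Take $w=BA_{q'}^+Dg^{nq'}$. Then $\|w\|\le2e^{\lambda N}/\kappa$, and
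\[
Dg^{nq'}({\rm Id}-D\sigma(t_0)w)=({\rm Id}-A_{q'}A_{q'}^+)Dg^{nq'}.
\]
Composing with $Dg^{n(q-q')}$ proves (iv).
\end{proof}

We now fix the constants. Let
\[
\alpha=\frac{c_1}{2(\lambda+c_1)},\qquad\eta_1=\frac{\alpha c_1}4,\qquad\vartheta=e^{P-\alpha c_1/2},
\]
and take $r$ large, with $k\lambda/r\le\alpha c_1/8$. Put $\omega(\theta)=e^{-c_1N}$ for good pieces and $\omega(\theta)=e^{\lambda N}$ for bad ones. Item (ii) gives
\begin{equation}\label{eq:sum}
\sum_\theta W(\theta)\,\omega(\theta)^\alpha\le2e^{(P-3\alpha c_1/4)N}.
\end{equation}
Once a large $N$ is chosen, we shrink $\cU$ and take $\cV$ small. We may then assume that for $g\in\cU$ and $\varphi\in\cV$ we have $|e^{S_N\varphi\circ\sigma\theta}|\le2W(\theta)$, where the Birkhoff sum is taken along $g$.

\begin{cor}\label{cor:vol}
For $g\in\cU$, real $\varphi$ uniformly close to $\phi$, and $j\ne k$, we have $v_j(g,\varphi)\le\log\vartheta$.
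\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:core} to $\sigma$, then to each $g^N\sigma\theta$, and so on. If $j<k$, all pieces are bad and each resulting cube has volume at most $1$. If $j>k$, a bounded cube $\gamma$ has volume at most $\sup s_{k+1}(D\gamma)^\alpha$, and each step multiplies this quantity by at most $\omega(\theta)^\alpha$. In both cases \eqref{eq:sum} bounds the weighted volume after $q$ steps by $\vartheta^{qN}$.
\end{proof}

Since $P=\max_jv_j$, the corollary shows that (VG0) and (VG1) imply (VG). This completes the proof of Proposition~\ref{prop:vg}.

\section{Proof of Proposition~\ref{prop:spec}}

It suffices to prove the norm estimates for densities and for cubes in $\cC^r_k$. Write $u(\gamma;a)$ for the integral defining $u(\gamma)$, with an extra factor $a\in C^k(I^k)$. Integrating by parts once in each variable gives
\[
\Big|\int_{I^k}ah\Big|\le2^k\|a\|_{C^k}\sup_{J}\Big|\int_Jh\Big|,
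\]
where $J$ ranges over coordinate boxes. The restriction of a bounded cube to a box is, after rescaling, a bounded cube. Hence, for $\gamma,\hat\gamma\in\cC^r_k$,
\begin{align}
|u(\gamma;a)|&\le2^k\|a\|_{C^k}|u|_w,\label{eq:m1}\\
|u(\gamma;a)-u(\hat\gamma;\hat a)|&\le2^k\|a\|_{C^k}[u]\,\|\gamma-\hat\gamma\|_\infty^\alpha+2^k\|a-\hat a\|_{C^k}|u|_w.\label{eq:m2}
\end{align}

\medskip\noindent\textbf{Proof of item (i).}
The bound for multiplication follows from \eqref{eq:m1}, \eqref{eq:m2} and \eqref{eq:interp}, since $\alpha\le1-k/r$. We may assume that $\cU$ is bounded in $C^{r+1}$ and that $\cV$ is bounded. One fixed cutting of $I^k$ into equal subcubes then makes every $g\sigma$ bounded on each subcube. So \eqref{eq:m1} and \eqref{eq:m2} give the perturbation estimate. They also show that $\cL$ is uniformly bounded for each of the two norms.

\medskip\noindent\textbf{Proof of item (ii).}
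We show that
\begin{equation}\label{eq:LY}
[\cL^Nu]\le\vartheta^N[u]+C_N|u|_w.
\end{equation}
Let $\sigma,\tilde\sigma\in\cC^r_k$, $\xi=\sigma-\tilde\sigma$ and $\eps=\|\xi\|_\infty$. Pairs with $\eps\ge\eps_0(N)$ are covered by the second term of \eqref{eq:LY}, so we may take $\eps$ small. Below, $o(1)$ refers to $\eps\to0$ with $N$ fixed, uniformly in $\sigma,\tilde\sigma$ and $g$.

We first reparametrise $\tilde\sigma$. Subdivide $\sigma$ by Lemma~\ref{lem:core}. Take a smooth partition of unity on $I^k$ whose supports are small in terms of $N$ alone. To each support which meets a good piece, assign the map $w$ from Lemma~\ref{lem:core}(iv) at a point of the intersection. To the other supports assign $0$. Averaging gives a smooth function $w(t)$ which vanishes near $\partial I^k$ and has $\|w\|_{C^r}\le C_N$. By convexity and uniform continuity,
\begin{equation}\label{eq:w}
\|Dg^N_{\sigma}({\rm Id}-D\sigma\,w)\|\le
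\begin{cases}2e^{-c_1N}&\text{on good pieces,}\\ e^{\lambda N}&\text{everywhere.}\end{cases}
\end{equation}
By \eqref{eq:interp}, $\|\xi\|_{C^{r-1}}=o(1)$. So ${\rm id}+w\xi$ is a diffeomorphism of $I^k$. Put $\hat\sigma=\tilde\sigma\circ({\rm id}+w\xi)$. Then $\cL^Nu(\hat\sigma)=\cL^Nu(\tilde\sigma)$.

Taylor's formula gives $\sigma-\hat\sigma=({\rm Id}-D\sigma\,w)\xi+o(\eps)$. Hence, by \eqref{eq:w},
\begin{equation}\label{eq:close}
\|g^N\sigma\theta-g^N\hat\sigma\theta\|_\infty\le3\,\omega(\theta)\,\eps.
\end{equation}

Next we control the derivatives. The chain rule gives $\|\hat\sigma-\sigma\|_{C^{r-1}}=o(1)$ and
\[
D^r\hat\sigma=(D^r\tilde\sigma)\circ({\rm id}+w\xi)+D\sigma\,w\,D^r\xi+o(1).
\]
Thus the derivatives of $g^N\hat\sigma-g^N\sigma$ of order less than $r$ are $o(1)$. The derivative of order $r$ equals $Dg^N_\sigma(D^r\hat\sigma-D^r\sigma)+o(1)$. Its norm is at most $7e^{\lambda N}$, since $\|Dg^N_\sigma D\sigma\,w\|\le2e^{\lambda N}$ by \eqref{eq:w}. After composition with the bounded map $\theta$, the same holds with $8e^{\lambda N}$.

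Cut each piece into $\lceil(16e^{\lambda N})^{1/r}\rceil^k$ equal subcubes, and keep the notation $\theta$. Now $\gamma=g^N\sigma\theta$ and $\hat\gamma=g^N\hat\sigma\theta$ are both bounded. Let $a=e^{S_N\varphi\circ\sigma\theta}$ and $\hat a=e^{S_N\varphi\circ\hat\sigma\theta}$. Then
\[
\cL^Nu(\sigma)-\cL^Nu(\tilde\sigma)=\sum_\theta\big(u(\gamma;a)-u(\hat\gamma;\hat a)\big).
\]
By Lemma~\ref{lem:core}(i), $\|a\|_{C^k}\le CN^kW(\theta)$, with $C$ independent of $N$. By \eqref{eq:interp},
\[
\|a-\hat a\|_{C^k}\le C_N\|\sigma-\hat\sigma\|_{C^k}\le C_N\eps^\alpha.
\]
The number of pieces is at most $C_N$, because their weights are bounded below. Combining \eqref{eq:m2}, \eqref{eq:close} and \eqref{eq:sum}, we obtain
\[
|\cL^Nu(\sigma)-\cL^Nu(\tilde\sigma)|\le\eps^\alpha\Big(CN^ke^{k\lambda N/r}e^{(P-3\alpha c_1/4)N}[u]+C_N|u|_w\Big).
\]
Since $k\lambda/r\le\alpha c_1/8$, this gives \eqref{eq:LY} for large $N$. Iteration gives the inequality in (ii). Hennion's theorem \cite{H} gives the bound on the essential spectral radius.

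\medskip\noindent\textbf{Proof of item (iii).}
Let $\cL\ell=z\ell$ with $\ell\ne0$. Fix $\eta>0$ and a large $r'\ge r$. The function $\ell$ is continuous, and it is additive under cutting into subcubes. By cutting, smoothing and cutting again, we find $\sigma\in\cC_k^{r'}$ with $\ell(\sigma)\neq0$. Apply Lemma~\ref{lem:yomdin} to $(g,\re\varphi)$ with $r'$, and use \eqref{eq:m1}. For large $n$ this gives
\[
|z|^n|\ell(\sigma)|=|\cL^n\ell(\sigma)|\le Cn^ke^{(P(g,\re\varphi)+2\eta)n}|\ell|_w.
\]
So $|z|\le e^{P(g,\re\varphi)}$.

Let $\varphi$ be real, and let $\rho$ be the spectral radius of $\cL$. Since $\cL^n{\rm Vol}(\sigma)$ is the weighted volume, $\rho\ge e^{v_k(g,\varphi)}$. Suppose that $P(g,\varphi)>\log\vartheta$. By Corollary~\ref{cor:vol} and Proposition~\ref{prop:vg}(i), the pair $(g,\varphi)$ then satisfies (VG), and $v_k(g,\varphi)=P(g,\varphi)$. So $\rho>\vartheta$ is the modulus of an eigenvalue, and $\rho=e^{P(g,\varphi)}$.

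Each density satisfies $|u|\le C\,{\rm Vol}$. Therefore, for $|z|>\rho$,
\[
|(z-\cL)^{-1}u|_w\le C\,\big|(|z|-\cL)^{-1}{\rm Vol}\big|_w.
\]
If $\rho$ were not an eigenvalue, the right side would stay bounded as $|z|\downarrow\rho$. The resolvent would then have no pole on $|z|=\rho$, a contradiction.

It remains to check that $P(g,\varphi)>\log\vartheta$ near $(f,\phi)$. It holds at $(f,\phi)$, so $e^{P(f,\phi)}$ is an isolated eigenvalue of $\cL_{f,\phi}$. Let $m$ be its algebraic multiplicity. Let $\Gamma$ be a small circle around it, enclosing no other point of the spectrum and lying in $\{|z|\ge\vartheta'\}$ for some $\vartheta'>\vartheta$. Items (i) and (ii) are the hypotheses of the theorem of Keller and Liverani \cite[Theorem 1 and Corollary 1]{KL}. After shrinking $\cU$ and $\cV$, it gives:
\begin{equation}\label{eq:KL}
\begin{gathered}
\|(z-\cL_{g,\varphi})^{-1}\|\le C\ \text{ for }z\in\Gamma,\\
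\cL_{g,\varphi}\text{ has exactly $m$ eigenvalues inside $\Gamma$, counted with multiplicity.}
\end{gathered}
\end{equation}
The bound on eigenvalues now gives $P(g,\varphi)>\log\vartheta$. This completes the proof of the proposition. \qed

\medskip
The same theorem shows that the spectral radius is continuous at $(f,\phi)$. So we may also assume that $e^{P(g,\varphi)}$ lies inside $\Gamma$ for real $\varphi$.

\section{Proofs of the main abstract results}

\subsection{Proof of Theorem~\ref{thm:holder}}

Fix a real $\varphi\in\cV$. Write $\cL_g=\cL_{g,\varphi}$, $R_g(z)=(z-\cL_g)^{-1}$ and $\eps=\|g-g'\|_\infty$. We have
\[
R_g(z)=\sum_{i<n}z^{-i-1}\cL_g^i+z^{-n}R_g(z)\cL_g^n.
\]
For $z\in\Gamma$, Proposition~\ref{prop:spec}(ii) and \eqref{eq:KL} therefore give
\[
|R_g(z)\ell|_w\le C(\vartheta/\vartheta')^n\|\ell\|+C(b/\vartheta')^n|\ell|_w.
\]
Insert this in the identity $R_g-R_{g'}=R_g(\cL_g-\cL_{g'})R_{g'}$. Use Proposition~\ref{prop:spec}(i), and take $n$ to be a small multiple of $\log(1/\eps)$. We obtain $\beta_0>0$ such that
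\[
|(R_g(z)-R_{g'}(z))\ell|_w\le C\eps^{\beta_0}\|\ell\|\qquad(z\in\Gamma).
\]

Let $\rho=e^{P(g,\varphi)}$ and $\cL_g\ell=\rho\ell$, with $|\ell|_w=1$. Proposition~\ref{prop:spec}(ii) gives $\|\ell\|\le C$. Let $H$ be the monic polynomial of degree $m$ whose roots are the eigenvalues of $\cL_{g'}$ inside $\Gamma$. Then $HR_{g'}$ is holomorphic inside $\Gamma$, so
\[
H(\rho)\ell=\frac1{2\pi i}\oint_\Gamma H(z)\big(R_g(z)-R_{g'}(z)\big)\ell\,dz.
\]
Hence $|H(\rho)|\le C\eps^{\beta_0}$. All roots of $H$ have modulus at most $e^{P(g',\varphi)}$. It follows that $e^{P(g,\varphi)}-e^{P(g',\varphi)}\le C\eps^{\beta_0/m}$. Exchanging $g$ and $g'$ proves the theorem, with $\beta=\beta_0/m$. \qed

\subsection{Proof of Theorem~\ref{thm:finite}}

Subtract a constant from $\phi$ so that $P(f,\phi)=0$. Let $\cL=\cL_{f,\phi}$, let $\Pi$ be its spectral projection at $1$, and let $E$ be the range of $\Pi$. So $\dim E=m$. The eigenvalue $1$ need not be simple, and we have not excluded Jordan blocks. The next lemma shows that the pressure nevertheless has a quadratic remainder. Let $\mathcal E$ be the set of equilibrium states of $(f,\phi)$.

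\begin{lemma}\label{lem:quad}
Let $\psi\in C^{k+1}$ be real, and put $p(s)=P(f,\phi+s\psi)$. There are real numbers $a_1\le\dots\le a_m$ such that
\[
a_1=\min_{\mu\in\mathcal E}\mu(\psi),\qquad a_m=\max_{\mu\in\mathcal E}\mu(\psi),\qquad\sum_ia_i=\tr(\Pi\psi|_E).
\]
Moreover, $p(s)=a_ms+O(s^2)$ as $s\downarrow0$.
\end{lemma}

\begin{proof}
The family $\cL_{f,\phi+s\psi}=e^{s\psi}\cL$ is analytic in $s\in\mathbb C$. For small $s$, write its $m$ eigenvalues near $1$ as $e^{y_i(s)}$, with $y_i(0)=0$. Each $y_i$ is a convergent Puiseux series, and all its determinations give eigenvalues \cite[II.1, VII.1]{Kato}. By Proposition~\ref{prop:spec}(iii),
\begin{equation}\label{eq:re}
\re y_i(s)\le p(\re s).
\end{equation}
In particular $\re y_i\le0$ on the imaginary axis.

Let $a_i$ be the real part of the coefficient of $s$ in $y_i$. Then $y_i(s)-a_is$ also has non-positive real part on the imaginary axis. Suppose that its first nonzero term is $zs^\gamma$, with $0<\gamma<2$. Along the rays $\arg s=\pi/2+l\pi$, $l\in\mathbb Z$, this term has arguments
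\[
\arg z+\gamma\pi/2+l\gamma\pi.
\]
If $\gamma\ne1$, these are the directions of the vertices of a regular polygon with at least three sides. If $\gamma=1$, then $z$ is imaginary, and they are the two real directions. In both cases one direction has positive real part, a contradiction. Hence $y_i(s)=a_is+O(|s|^2)$.

For small real $s$, \eqref{eq:re} and Proposition~\ref{prop:spec}(iii) give
\[
p(s)=\max_i\re y_i(s)=\max_ia_is+O(s^2).
\]
Taking one-sided derivatives identifies the smallest and largest $a_i$. Finally, $\sum_iy_i(s)$ is the logarithm of the determinant of $e^{s\psi}\cL$ on its spectral subspace. Its derivative at $0$ is $\tr\big((\cL|_E)^{-1}\Pi\psi\cL|_E\big)=\tr(\Pi\psi|_E)$.
\end{proof}

\noindent\textbf{Finiteness.}
Define $\mu_*(\psi)=\tr(\Pi\psi|_E)$. If $\psi\ge0$, then all $a_i\ge0$, so
\[
\mu_*(\psi)\ge a_m\ge\mu(\psi)\qquad\text{for every }\mu\in\mathcal E.
\]
Thus $\mu_*$ is a positive measure of total mass $m$ which dominates every equilibrium state. Distinct ergodic measures are mutually singular. So there are at most $m$ ergodic equilibrium states, say $\mu_1,\dots,\mu_J$.

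The lemma also gives $\mu_*(\psi)/m\le\max_{\mathcal E}\mu(\psi)$ for all $\psi$. Hence $\mu_*/m\in\mathcal E$, and $\mu_*=\sum_im_i\mu_i$ with all $m_i\ge1$. The $\mu_i$ are linearly independent, so we can fix smooth real functions $h_i$ with
\begin{equation}\label{eq:dual}
\mu_j(h_i)=\delta_{ij},\qquad\sum_ih_i=1.
\end{equation}

\noindent\textbf{Mixing.}
From $\cL(\psi\ell)=(\psi\circ f)\cL\ell$ we get
\[
\mu_*\big(h_i\cdot(\psi_1\cdot\psi_2\circ f^n)\circ f^l\big)=\tr\big(\Pi h_i\cL^l\psi_1\cL^n\psi_2(\cL|_E)^{-n-l}\big).
\]
Up to an exponentially small error, $\cL^l$ is a finite sum of terms $\zeta^l$ times a polynomial in $l$, where $\zeta$ runs over the eigenvalues of modulus one. Also, $(\cL|_E)^{-l}$ is a polynomial in $l$. So, for fixed $n$, the right side equals $\sum_\zeta\zeta^lH_\zeta(l)+o(1)$ with polynomials $H_\zeta$. The left side is bounded, so each $H_\zeta$ is constant, equal to $H_\zeta(0)$. Taking Ces\`aro limits in $l$ and using \eqref{eq:dual}, we find
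\[
m_i\,\mu_i(\psi_1\cdot\psi_2\circ f^n)=\tr\big(\Pi h_i\Pi\psi_1\cL^n\psi_2(\cL|_E)^{-n}\big).
\]
The same reasoning in the variable $n$ gives, for some $\vartheta_1<1$,
\[
\mu_i(\psi_1\cdot\psi_2\circ f^n)=\sum_\zeta\zeta^nc_\zeta(\psi_1,\psi_2)+O\big(\vartheta_1^n\|\psi_1\|_{C^{k+1}}\|\psi_2\|_{C^{k+1}}\big).
\]
By the mean ergodic theorem, $c_\zeta$ is the integral of $\psi_1$ against the projection of $\psi_2$ onto the $\zeta$-eigenspace of $f$ in $L^2(\mu_i)$. By the same theorem and the density of $C^{k+1}$, there are no other eigenvalues in $L^2(\mu_i)$. The eigenvalues of an ergodic system form a group. This group is therefore finite, say of order $q$. When $q$ divides $n$, the main term equals $\mu_i(\psi_1\mathbb E_{\mu_i}(\psi_2|\mathcal I_q))$. \qed

\subsection{Proof of Theorem~\ref{thm:ekp}}

Keep the normalisation $P(f,\phi)=0$, and put
\[
\delta=\delta(g,\nu)=P(g,\phi)-P_\nu(g,\phi)+\|f-g\|_\infty^\beta.
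\]
If $\delta=0$, then $\nu\in\mathcal E$. So assume $\delta>0$, and fix a real $\psi\in C^{k+1}$. For $0<s\le s_0(\psi)$, Theorem~\ref{thm:holder} and Lemma~\ref{lem:quad} give
\[
s\,\nu(\psi)\le P(g,\phi+s\psi)-P_\nu(g,\phi)\le p(s)+C\delta\le s\max_i\mu_i(\psi)+C_\psi s^2+C\delta.
\]
Take $s=\sqrt\delta$ if $\sqrt\delta\le s_0(\psi)$, and use the trivial bound otherwise. This yields
\begin{equation}\label{eq:onesided}
\nu(\psi)\le\max_i\mu_i(\psi)+C_\psi\sqrt\delta,
\end{equation}
with $C_\psi$ independent of $g$ and $\nu$.

It remains to make the constant uniform in $\psi$. Let $Y$ be the closed subspace of $C^{k+1}$ on which all $\mu_i$ vanish. By \eqref{eq:onesided} for $\pm\psi$, the functionals $\nu/\sqrt{\delta(g,\nu)}$ are pointwise bounded on $Y$. The Banach--Steinhaus theorem gives $|\nu(\psi)|\le C\|\psi\|_{C^{k+1}}\sqrt\delta$ on $Y$.

Applying \eqref{eq:onesided} to $-h_i$ gives $\nu(h_i)\ge-C\sqrt\delta$. Since $\sum_i\nu(h_i)=1$, there is a probability vector $(t_i)$ with $|t_i-\nu(h_i)|\le C\sqrt\delta$. Put $\mu=\sum_it_i\mu_i$. Every $\psi$ can be written as $\psi_Y+\sum_i\mu_i(\psi)h_i$, with $\psi_Y\in Y$ and $\|\psi_Y\|_{C^{k+1}}\le C\|\psi\|_{C^{k+1}}$. Then
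\[
\nu(\psi)-\mu(\psi)=\nu(\psi_Y)+\sum_i\mu_i(\psi)\big(\nu(h_i)-t_i\big),
\]
and the theorem follows. \qed

\section{Applications}\label{sec:app}

\subsection{Maps with critical points}

For a $C^\infty$ self-map of a surface with positive entropy, and $\phi=0$, assumption (VG) says only that lengths and areas grow at different rates. For $k=d$, (VG1) is empty, and (VG) is Buzzi's entropy-expanding condition \cite{Bu2}. In the following cases positive entropy is enough.

\begin{prop}\label{prop:one}
Suppose that $f$ does not expand areas, that is, $\|\Lambda^2Df\|\le1$, or that $f$ is a surface diffeomorphism. Then (VG) holds with $k=1$ whenever $\max_\nu\nu(\phi)<P(f,\phi)$. In particular, if $h_{\rm top}(f)>0$, then Theorems~\ref{thm:finite}--\ref{thm:ekp} apply to the measures of maximal entropy.
\end{prop}

\begin{proof}
The assumed inequality is (VG0). Let $c=(P-Q_0)/2$. An ergodic $\nu$ with $P_\nu>P-c$ has entropy larger than $c$. In the first case, Ruelle's inequality gives $\chi_2\le-\chi_1<-c$. In the second case, apply Ruelle's inequality to $f^{-1}$.
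\end{proof}

The first case allows any dimension and any critical set. It contains all circle maps. It also contains the H\'enon-type maps $(x,y)\mapsto(a(x)+y,\,b(x))$ of $\T^2$, where $a$ and $b$ are any $C^\infty$ circle maps with $|b'|\le1$. These are critical along $\{b'=0\}$.

There are also explicit examples for every $k$.

\begin{prop}
Let $1\le k\le d$, and let $K>4^{k-1}$ be an integer. Let $a:\T^d\to\R^k$ and $b:\T^d\to\R^{d-k}$ be $C^\infty$, with $\|Da\|\le2K$ and $\|Db\|<4^{-k}$. Then the map
\[
f(x,y)=(Kx+a(x,y),\,b(x,y))
\]
of $\T^k\times\T^{d-k}$ satisfies (VG) with $\phi=0$.
\end{prop}

\begin{proof}
The image of $\T^k\times\{0\}$ under $f^n$ projects to $\T^k$ with degree $K^{kn}$. So $v_k\ge k\log K$. We have $s_1(Df)\le4K$ and $s_{k+1}(Df)\le\|Db\|$. Hence $v_j\le\log\sup\|\Lambda^jDf\|<k\log K$ for $j\ne k$.
\end{proof}

Since $Da$ may cancel the linear part on large open sets, these maps can have folds, sinks, and critical sets with interior.

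\subsection{Suspensions over smooth maps}

We end with a class of continuous time systems, in the spirit of \cite{ITT}. Let $f$ be as in Proposition~\ref{prop:one}, with positive entropy. Let $\tau>0$ be a $C^2$ roof function, and let $F$ be the suspension semiflow, with entropy $h_F>0$. For a bounded observable $\psi$ on the suspension space, write $\bar\psi(x)=\int_0^{\tau(x)}\psi(x,t)\,dt$.

\begin{prop}
The semiflow $F$ has finitely many ergodic measures of maximal entropy. There is $C>0$ such that, for every $F$-invariant probability measure $\tilde\nu$, some measure of maximal entropy $\tilde\mu$ satisfies
\[
\left|\int\psi\,d\tilde\nu-\int\psi\,d\tilde\mu\right|\le C\|\bar\psi\|_{C^2}\sqrt{h_F-h_F(\tilde\nu)}
\]
for all $\psi$ with $\bar\psi\in C^2$.
\end{prop}

\begin{proof}
Let $\phi=-h_F\tau$, and let $\nu$ be the base measure of $\tilde\nu$. The formulas of Abramov and Kac give $P(f,\phi)=0$ and
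\[
h_F-h_F(\tilde\nu)=\frac{-P_\nu(f,\phi)}{\nu(\tau)},\qquad\int\psi\,d\tilde\nu=\frac{\nu(\bar\psi)}{\nu(\tau)}.
\]
So measures of maximal entropy of $F$ correspond to equilibrium states of $\phi$. Since $\max\phi<0$, Proposition~\ref{prop:one} gives (VG) with $k=1$. Theorem~\ref{thm:finite} gives finiteness. The inequality follows from Theorem~\ref{thm:ekp} with $g=f$, applied to $\bar\psi$ and to $\tau$.
\end{proof}

\begin{thebibliography}{BCS3}

\bibitem[B]{Bur} D.~Burguet, \emph{Maximal measure and entropic continuity of Lyapunov exponents for $C^r$ surface diffeomorphisms with large entropy.} Ann.\ Henri Poincar\'e \textbf{25} (2024).

\bibitem[BLT]{BLT} D.~Burguet, G.~Liao, Y.~Tong, \emph{Entropic continuity of Lyapunov exponents in arbitrary dimension.} arXiv:2611.34165.

\bibitem[Bu1]{Bu1} J.~Buzzi, \emph{Intrinsic ergodicity of smooth interval maps.} Israel J.\ Math.\ \textbf{100} (1997) 125--161.

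\bibitem[Bu2]{Bu2} J.~Buzzi, \emph{Dimensional entropies and semi-uniform hyperbolicity.} In: New Trends in Mathematical Physics, Springer, 2009.

\bibitem[Bu3]{Bu3} J.~Buzzi, \emph{Puzzles of quasi-finite type, zeta functions and symbolic dynamics for multi-dimensional maps.} Ann.\ Inst.\ Fourier \textbf{60} (2010) 801--852.

\bibitem[BCS1]{BCS1} J.~Buzzi, S.~Crovisier, O.~Sarig, \emph{Measures of maximal entropy for surface diffeomorphisms.} Ann.\ of Math.\ \textbf{195} (2022) 421--508.

\bibitem[BCS2]{BCS2} J.~Buzzi, S.~Crovisier, O.~Sarig, \emph{Continuity properties of Lyapunov exponents for surface diffeomorphisms.} Invent.\ Math.\ \textbf{230} (2022) 767--849.

\bibitem[BCS3]{BCS3} J.~Buzzi, S.~Crovisier, O.~Sarig, \emph{Strong positive recurrence and exponential mixing for diffeomorphisms.} arXiv:2501.07455.

\bibitem[DL]{DL} M.~Demers, C.~Liverani, \emph{Stability of statistical properties in two-dimensional piecewise hyperbolic maps.} Trans.\ Amer.\ Math.\ Soc.\ \textbf{360} (2008) 4777--4814.

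\bibitem[DS]{DS} T.-C.~Dinh, N.~Sibony, \emph{Super-potentials of positive closed currents, intersection theory and dynamics.} Acta Math.\ \textbf{203} (2009) 1--82.

\bibitem[Gh]{Gh} M.~Ghezal, \emph{Finiteness of measures of maximal entropy for smooth saddle surface endomorphisms.} Preprint, 2025.

\bibitem[GL]{GL} S.~Gou\"ezel, C.~Liverani, \emph{Compact locally maximal hyperbolic sets for smooth maps: fine statistical properties.} J.\ Differential Geom.\ \textbf{79} (2008) 433--477.

\bibitem[Gr]{Gr} M.~Gromov, \emph{Entropy, homology and semialgebraic geometry.} Ast\'erisque \textbf{145--146} (1987) 225--240.

\bibitem[H]{H} H.~Hennion, \emph{Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens.} Proc.\ Amer.\ Math.\ Soc.\ \textbf{118} (1993) 627--634.

\bibitem[ITT]{ITT} G.~Iommi, D.~Terhesiu, M.~Todd, \emph{H\"older continuity of measures for heavy tail potentials.} arXiv preprint, 2023.

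\bibitem[K]{K} S.~Kadyrov, \emph{Effective uniqueness of Parry measure and exceptional sets in ergodic theory.} Monatsh.\ Math.\ \textbf{178} (2015) 237--249.

\bibitem[Kat]{Kato} T.~Kato, \emph{Perturbation Theory for Linear Operators.} 2nd ed., Springer, 1976.

\bibitem[Ka]{Ka} A.~Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms.} Publ.\ Math.\ IH\'ES \textbf{51} (1980) 137--173.

\bibitem[KL]{KL} G.~Keller, C.~Liverani, \emph{Stability of the spectrum for transfer operators.} Ann.\ Scuola Norm.\ Sup.\ Pisa \textbf{28} (1999) 141--152.

\bibitem[KM]{KM} T.~Kim, R.~Mor, \emph{Large deviations and applications in homogeneous dynamics.} arXiv:2610.32814.

\bibitem[KPV]{KPV} B.~Kocel-Cynk, W.~Paw\l ucki, A.~Valette, \emph{$C^p$-parametrization in o-minimal structures.} Canad.\ Math.\ Bull.\ \textbf{62} (2019) 99--108.

\bibitem[LY]{LY} C.~Luo, D.~Yang, \emph{Strong positive recurrence for potential and exponential mixing of equilibrium states of surface diffeomorphisms.} arXiv:2602.04275.

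\bibitem[N1]{N1} S.~Newhouse, \emph{Entropy and volume.} Ergodic Theory Dynam.\ Systems \textbf{8}$^*$ (1988) 283--299.

\bibitem[N2]{N2} S.~Newhouse, \emph{Continuity properties of entropy.} Ann.\ of Math.\ \textbf{129} (1989) 215--235.

\bibitem[P]{P} F.~Polo, \emph{Equidistribution in chaotic dynamical systems.} Ph.D.\ thesis, The Ohio State University, 2011.

\bibitem[Pr]{Pr} F.~Przytycki, \emph{An upper estimation for topological entropy of diffeomorphisms.} Invent.\ Math.\ \textbf{59} (1980) 205--213.

\bibitem[R]{R} D.~Ruelle, \emph{Ergodic theory of differentiable dynamical systems.} Publ.\ Math.\ IH\'ES \textbf{50} (1979) 27--58.

\bibitem[RS]{RS} R.~R\"uhr, O.~Sarig, \emph{Effective intrinsic ergodicity for countable state Markov shifts.} Israel J.\ Math.\ \textbf{251} (2022) 679--735.

\bibitem[W]{W} P.~Walters, \emph{An Introduction to Ergodic Theory.} Springer, 1982.

\bibitem[Y]{Y} Y.~Yomdin, \emph{Volume growth and entropy.} Israel J.\ Math.\ \textbf{57} (1987) 285--300.

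\bibitem[YC]{YC} Y.~Yomdin, G.~Comte, \emph{Tame Geometry with Application in Smooth Analysis.} Lecture Notes in Math.\ \textbf{1834}, Springer, 2004.

\end{thebibliography}
\end{document}
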